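\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Ec}{\mathcal E}
\newcommand{\ee}{\mathbf e}
\newcommand{\1}{\mathbf 1}

\title[Fixed points of BBM in every dimension]{Fixed points of branching Brownian motion in every dimension and for every supercritical offspring law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the locally finite fixed points of branching Brownian motion in
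$\R^d$, for every $d\ge1$, every drift and every supercritical offspring law.
When the offspring mean is finite, they are parametrized by the laws of random
finite measures on a spherical cap. When it is infinite, only the empty process
is fixed. This extends the classification of Chen, Chowdhury, Shekhar and Zhu
\cite{CCSZ} for binary branching on the line. The main tool is a ratio limit
theorem for the F-KPP equation ahead of its front.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The setup and the goal.}
Let $L$ be a random variable in $\{0,1,2,\dots\}$. Except in Section
\ref{sec:remarks}, we assume $1<\E L<\infty$ and nothing more. In a branching
Brownian motion (BBM) in $\R^d$, particles follow independent standard Brownian
motions. At rate $b$, each one is replaced at its current position by a number
of children which is an independent copy of $L$. We take $b=1/(\E L-1)$, so that
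the mean population at time $t$ is $e^t$. Other rates reduce to this one by
scaling. For a BBM started at the origin, let $X_k(t)$, $k\le n(t)$, be the
positions at time $t$.

A point process is a random locally finite integer-valued measure on $\R^d$.
Given a point process $\theta=\sum_i\delta_{x_i}$, a vector $\lambda\in\R^d$ and
independent BBMs $X^i$, put
\[
 \theta_t^\lambda=\sum_i\sum_{k\le n^i(t)}\delta_{x_i+X_k^i(t)-\lambda t}.
\]
This measure may be locally infinite, so we follow \cite{CCSZ} and use Laplace
functionals, with $e^{-\infty}=0$.

\begin{definition}
A point process $\Pi$ is a fixed point of BBM with drift $\lambda$ if
$\E[e^{-\langle f,\Pi_t^\lambda\rangle}]=\E[e^{-\langle f,\Pi\rangle}]$ for all
$t\ge0$ and all $f\in C_c^+(\R^d)$.
\end{definition}

Replacing $f$ by $\varepsilon f$ and letting $\varepsilon\to0$, one sees that
this holds exactly when $\Pi_t^\lambda$ is almost surely locally finite and has
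the law of $\Pi$.

The earlier classifications concern $d=1$. Kabluchko \cite{Kab} classified the
fixed points with locally finite intensity for $\lambda>\sqrt2$, in the setting
of branching random walks. He also constructed fixed points with exponential
intensity in $\R^d$. Chen, Garban and Shekhar \cite{CGS1} treated
$\lambda=\sqrt2$ for processes with a top particle, noting that their results
extend to the finite variance offspring laws of \cite{ABK}. They studied domains
of attraction in \cite{CGS2}. Chen, Chowdhury, Shekhar and Zhu \cite{CCSZ}
removed all assumptions on $\Pi$: for $L\equiv2$ and $\lambda\ge\sqrt2$, the
fixed points are the random shifts of one extremal process
$\widetilde\Ec_\infty^\lambda$. For $\lambda=\sqrt2$ this is the process of
\cite{ABBS,ABK}. The proofs in \cite{CGS1,CGS2,CCSZ} rest on Bramson's sharp
estimates \cite{Bra}, which are one-dimensional and need moments of $L$ beyond
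the first. Our goal is to remove both restrictions.

\subsection{Main results}
Let $B_R$ be the closed ball of radius $R$ centred at $0$, and $B=B_1$. Let $\T$
be the set of Borel functions $\phi\ge0$ with $\phi(x)\le Ae^{-a|x|^2}$ for some
$A,a>0$. For $\phi\in\T$ define
\[
 U_t\phi(x)=1-\E\prod_{k\le n(t)}\bigl(1-(\phi\wedge1)(x+X_k(t))\bigr),\qquad
 u_t=U_t\1_B,\qquad Q_{t,x}(\phi)=\frac{U_t\phi(x)}{u_t(x)}.
\]
Thus $u_t(x)$ is the probability that a BBM started at $x$ has a particle in $B$
at time $t$. By Theorem \ref{thm:ratio} below, the limit
\[
 C_\xi(\phi)=\lim_{t\to\infty}Q_{t,-\xi t}(\phi)
\]
exists for $|\xi|\ge\sqrt2$ and is continuous in $\xi$. Put
$\gamma(\xi)=1+|\xi|^2/2$ and
\[
 \Gamma_\lambda=\{\xi\in\R^d:\ \gamma(\xi)=\lambda\cdot\xi,\ |\xi|\ge\sqrt2\}.
\]
This is the part of the sphere $|\xi-\lambda|^2=|\lambda|^2-2$ on which
$\lambda\cdot\xi\ge2$.

\begin{theorem}\label{thm:main}
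Let $d\ge1$, $\lambda\in\R^d$ and $1<\E L<\infty$. For every random finite
measure $\Lambda$ on $\Gamma_\lambda$ there is a point process $\Ec^\Lambda$ with
\begin{equation}\label{eq:laplace}
 \E\bigl[e^{-\langle f,\Ec^\Lambda\rangle}\bigr]
 =\E\exp\Bigl(-\int C_\xi(1-e^{-f})\,\Lambda(d\xi)\Bigr),\qquad f\in C_c^+(\R^d).
\end{equation}
A point process $\Pi$ is a fixed point of BBM with drift $\lambda$ if and only if
$\Pi\overset d=\Ec^\Lambda$ for some such $\Lambda$. The law of $\Lambda$ is
determined by that of $\Pi$.
\end{theorem}

\begin{corollary}\label{cor:cases}
\begin{enumerate}
\item If $|\lambda|<\sqrt2$, the only fixed point is the empty process.
\item Suppose that $|\lambda|=\sqrt2$, or that $d=1$ and $|\lambda|>\sqrt2$. Put
$\ee=\lambda/|\lambda|$ and $\xi=(|\lambda|+\sqrt{|\lambda|^2-2})\,\ee$. The
fixed points are the translates of $\Ec^{\delta_\xi}$ by $S\ee$, where
$S\in[-\infty,\infty)$ is independent of $\Ec^{\delta_\xi}$ and $S=-\infty$ gives
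the empty process.
\item If $d\ge2$ and $|\lambda|>\sqrt2$, the processes $\Ec^{\delta_\xi}$,
$\xi\in\Gamma_\lambda$, form a $(d-1)$-parameter family of fixed points. None of
them is an independent random translate of another.
\end{enumerate}
\end{corollary}

\begin{remark}
Part (2) contains the classification of \cite{CCSZ}. Indeed, for $d=1$ and
$L\equiv2$, the process $\widetilde\Ec^\lambda_\infty$ is a fixed point, so it is
a shift of $\Ec^{\delta_\xi}$. The shift is deterministic, because both maxima
have Gumbel laws with exponent $\xi$. In case (3), the cap $\Gamma_\lambda$ has a
nonempty rim $\{|\xi|=\sqrt2\}$. So for $d\ge2$, fixed points of critical type
occur at every supercritical drift.
\end{remark}

\begin{remark}
The assumption $\E L<\infty$ cannot be weakened: if $\E L=\infty$, only the empty
process is fixed (Proposition \ref{prop:infinite}). We do not address the domains
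of attraction, which are the subject of the second theorem of \cite{CCSZ}.
\end{remark}

We deduce Theorem \ref{thm:main} from a statement about the F-KPP equation. Write
$\tau_y\phi=\phi(\cdot+y)$.

\begin{definition}
A sequence $(t_n,x_n)$ is admissible with velocity $\xi\in\R^d$ if
$t_n\to\infty$, $x_n/t_n\to-\xi$ and $u_{t_n}(x_n)\to0$. For $|\xi|\ge\sqrt2$, let
$\Hc_\xi$ be the set of monotone, subadditive and concave maps
$C:\T\to[0,\infty)$ such that $C(\1_B)=1$ and
\begin{equation}\label{eq:cov}
 C(\tau_yU_s\phi)=e^{\xi\cdot y+\gamma(\xi)s}\,C(\phi),\qquad y\in\R^d,\ s\ge0 .
\end{equation}
\end{definition}

\begin{theorem}\label{thm:ratio}
For $|\xi|\ge\sqrt2$, the set $\Hc_\xi$ has exactly one element $C_\xi$. For every
$\phi\in\T$ and every admissible sequence with velocity $\xi$, we have
$Q_{t_n,x_n}(\phi)\to C_\xi(\phi)$. The map $\xi\mapsto C_\xi(\phi)$ is continuous.
\end{theorem}

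On the line, and under higher moment assumptions, ratio limits of this kind come
from the asymptotics in \cite{Bra,CR,ABK,BH}. We never determine the asymptotics
of $u_t$ itself, and this is why a first moment suffices. Two related results in
higher dimensions, neither of which we use, are the description of the extremal
process in the radial direction \cite{BKLMZ} and the classification of entire
F-KPP solutions with $C^2$ reaction term \cite{GWZ}.

\subsection{Heuristic ideas and outline of the proof.}
In a fixed point, each particle at time $-t$ should have a small chance of
leaving a descendant in $B$ at time $0$. The successful families are then nearly
Poissonian. By Theorem \ref{thm:ratio}, the law of such a family depends only on
the velocity of its ancestor, and $\Lambda$ records the intensity of these
velocities. This way of looking at equilibria goes back to \cite{Lig,LMW}.

The main difficulty is to show that two limits $C,\tilde C$ of $Q_{t,x}$ with the
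same velocity coincide. We use the classical fact \cite{KPP} that an indicator is
steeper than any other initial datum. It implies that
\[
 h(R)=\log\bigl(\tilde C(\1_{B_R})/C(\1_{B_R})\bigr)
\]
is monotone, and that $C=\tilde C$ once $h$ is bounded. On the line, enlarging a
ball acts like translating it, so $h$ is bounded by \eqref{eq:cov}. For $d\ge2$
the two operations differ by a curvature term. We bound its effect on $h$ by a
small multiple of the increments of $h$ itself. This uses the monotonicity of a
Karlin--McGregor determinant in the potential.

\subsection{Organization of the paper.}
Section \ref{sec:prelim} collects facts about the F-KPP equation. Section
\ref{sec:adm} studies admissible sequences and their limits. Theorem
\ref{thm:ratio} is proved in Section \ref{sec:ratio}, and Theorem \ref{thm:main}
in Section \ref{sec:main}. Section \ref{sec:remarks} treats infinite mean.

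\subsection{Notations.}
The letters $K,c$ denote positive constants that may change from line to line,
and $P_t$ is the Brownian semigroup. Radial functions are also written as
functions of $\rho=|x|$. We put
\[
 u^R_t=U_t\1_{B_R},\qquad w^R_t=-\partial_\rho u_t^R,\qquad p_t=w^1_t/u_t .
\]
When $\xi$ is fixed, we write $\xi=v\ee$ with $v=|\xi|$, and $\gamma=\gamma(\xi)$.

\section{Preliminaries}\label{sec:prelim}

\subsection{BBM and the F-KPP equation}
The function $U_t\phi$ solves
\[
 \partial_tu=\tfrac12\Delta u+F(u),\qquad F(u)=b\bigl(1-u-\E(1-u)^L\bigr),
\]
with initial datum $\phi\wedge1$; see \cite{McK}. On $[0,1]$ the function $F$ is
concave and $C^1$, with $F(0)=0$, $F'(0)=1$ and $-b\le F'(u)\le F(u)/u\le1$. Hence
\begin{equation}\label{eq:heat}
 e^{-bt}P_t\phi\le U_t\phi\le e^tP_t\phi\qquad(0\le\phi\le1).
\end{equation}
In particular
\begin{equation}\label{eq:gauss}
 u_t(x)\le Kt^{-d/2}e^{\,t-(|x|-1)_+^2/2t},
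\end{equation}
so $u_t\to0$ uniformly on $\{|x|\ge\sqrt2\,t\}$.

The semigroup $U_t$ commutes with isometries. It is monotone and subadditive,
since $U_t\phi$ is the probability that some particle is marked when a particle at
$x$ is marked with probability $\phi(x)\wedge1$. It is concave, since a convex
combination of solutions is a subsolution. By \eqref{eq:heat}, each $\phi\in\T$ is
at most $Au_k$ for some $A\ge1$ and some integer $k$. By concavity,
\begin{equation}\label{eq:dom}
 U_t\phi\le Au_{t+k}\qquad\text{for all }t\ge0 .
\end{equation}

For $0\le\chi\le1$, let $U_t'(\chi)\psi$ be the derivative of $U_t$ at $\chi$ in
the direction $\psi$. It is the solution at time $t$ of
$\partial_sz=\frac12\Delta z+F'(U_s\chi)z$ with $z(0)=\psi$. If
$0\le\psi\le\chi$, then $F'(U_s\chi)\le F(U_s\psi)/U_s\psi$, and so
\begin{equation}\label{eq:lin}
 U_t'(\chi)\psi\le U_t\psi\qquad(0\le\psi\le\chi).
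\end{equation}

\subsection{Some classical results.}

\begin{lemma}\label{lem:speed}
\textup{(a)} If $v<\sqrt2$, then $\liminf_t\inf_{|x|\le vt}u_t(x)>0$. In
particular, the velocity of an admissible sequence has norm at least $\sqrt2$.

\textup{(b)} If $|x_t|/t\to v>\sqrt2$, then $t^{-1}\log u_t(x_t)\to1-v^2/2$.
\end{lemma}

\begin{proof}
Part (a) is the spreading theorem of \cite{AW}, applied on the interval between
$0$ and the positive zero of $F$. The upper bound in (b) is \eqref{eq:gauss}. For
the lower bound, use the Feynman--Kac formula with potential $F(u)/u$. Keep only
the paths that end in $B$ and stay within $\delta t$ of the linear path from $x_t$
to $0$. They have probability $e^{-v^2t/2+o(t)}$. Along them, \eqref{eq:gauss}
gives $F(u)/u=1-o(1)$ outside a time interval of length $K\delta t$. Let
$\delta\to0$.
\end{proof}

\begin{lemma}[\cite{Wid}; see also Theorem 1.1 of \cite{LZ}]\label{lem:widder}
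Every nonnegative solution of $\partial_sH=\frac12\partial_y^2H+H$ on $\R^2$ has
the form $H(s,y)=\int e^{\zeta y+\gamma(\zeta)s}\nu(d\zeta)$ for a finite measure
$\nu$ on $\R$.
\end{lemma}

\begin{lemma}[after \cite{KM}]\label{lem:KM}
Let $\Pc$ be the time $t$ solution operator of $\partial_sz=\frac12\Delta z+Vz$,
where $V(s,x)$ is bounded and radial. Let $\psi_1,\psi_2\ge0$ be bounded and
radial, with $\psi_1=0$ outside $B_r$ and $\psi_2=0$ on $B_r$. For
$\rho\le\tilde\rho$, the determinant
\[
 \Pc\psi_1(\rho)\,\Pc\psi_2(\tilde\rho)-\Pc\psi_2(\rho)\,\Pc\psi_1(\tilde\rho)
\]
is nonnegative and nondecreasing in $V$.
\end{lemma}

\begin{proof}
Write both products by the Feynman--Kac formula, using independent
$d$-dimensional Bessel processes $\omega,\tilde\omega$ started at
$\rho,\tilde\rho$. Exchanging the paths after their first meeting shows that the
pairs which meet cancel. What remains is
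\[
 \E\Bigl[\psi_1(\omega_t)\psi_2(\tilde\omega_t)\,
 e^{\int_0^t(V(t-s,\omega_s)+V(t-s,\tilde\omega_s))ds};\
 \omega<\tilde\omega\text{ on }[0,t]\Bigr].\qedhere
\]
\end{proof}

For radial $\chi$ with $0\le\chi\le1$, the difference $U_t\chi-u^R_t$ solves a
linear equation with a bounded radial potential. It therefore equals
$\Pc\psi_2-\Pc\psi_1$, where $\psi_1=(1-\chi)\1_{B_R}$ and
$\psi_2=\chi\1_{B_R^c}$. Lemma \ref{lem:KM} gives the \emph{single crossing
property}: for $\rho\le\tilde\rho$,
\begin{equation}\label{eq:cross}
 U_t\chi(\rho)>u^R_t(\rho)\quad\Longrightarrow\quad
 U_t\chi(\tilde\rho)\ge u^R_t(\tilde\rho).
\end{equation}

\subsection{An estimate on the slope.}

\begin{lemma}\label{lem:slope}
For $t,\rho>0$ and $\eta\ge0$ we have $w^R_t(\rho)>0$ and
\begin{equation}\label{eq:wshift}
 w_t^R(\rho+\eta)\ge e^{-a\eta-\eta^2/2t}\,w_t^R(\rho),\qquad
 a=\frac{(\rho-R)_+}{t}+\frac{d-1}{2\rho}.
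\end{equation}
Consequently $w^R_t/u^R_t\le a+t^{-1/2}$. For $t,R\ge1$ we also have
$w^R_t/u^R_t\le K+\rho/t$.
\end{lemma}

\begin{proof}
Differentiating the radial equation gives
\begin{equation}\label{eq:w}
 \partial_tw^R=\tfrac12\Delta w^R+\Bigl(F'(u^R)-\frac{d-1}{2\rho^2}\Bigr)w^R .
\end{equation}
Hence $\rho^{(d-1)/2}w^R$ solves the heat equation on $(0,\infty)$ with potential
$F'(u^R)-(d^2-1)/(8\rho^2)$. It vanishes at $0$ and its initial datum is
$R^{(d-1)/2}\delta_R$. With $\omega$ a one-dimensional Brownian bridge from $R$ to
$\rho$ in time $t$, we get
\[
 w^R_t(\rho)=\Bigl(\frac R\rho\Bigr)^{\frac{d-1}2}
 \frac{e^{-(\rho-R)^2/2t}}{\sqrt{2\pi t}}\,
 \E\Bigl[\1_{\{\min\omega>0\}}\,
 e^{\int_0^t\bigl(F'(u^R_s(\omega_s))-\frac{d^2-1}{8\omega_s^2}\bigr)ds}\Bigr].
\]
So $w^R>0$, and $F'(u^R_s)$ is nondecreasing in $\rho$. The expectation therefore
does not decrease when $\omega_s$ is replaced by $\omega_s+\eta s/t$. This is
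\eqref{eq:wshift}. Integrating it over $\eta$ and using
$\int_0^\infty e^{-a\eta-\eta^2/2t}d\eta\ge1/(a+t^{-1/2})$ gives the second claim.
The last claim follows for $\rho\ge1$. For $\rho\le1$ and $t\ge1$, the gradient of
$u^R_t$ is bounded, and $u^R_t\ge c$ by Lemma \ref{lem:speed}(a).
\end{proof}

In particular,
\begin{equation}\label{eq:harnack}
 u_t(x+y)\le e^{(K+|x|/t)|y|}\,u_t(x),\qquad t\ge1,\ x,y\in\R^d.
\end{equation}

\section{Some properties of admissible sequences}\label{sec:adm}

\subsection{The local exponent.}
Given an admissible sequence with velocity $\xi=v\ee$, and $\phi\in\T$, put
\[
 H_n^\phi(s,y)=U_{t_n+s}\phi(x_n+y)/u_{t_n}(x_n),\qquad (s,y)\in\R\times\R^d.
\]
Convergence of such functions will mean locally uniform convergence of the
functions and of their gradients in $y$.

\begin{lemma}\label{lem:compact}
The sequence $H_n^\phi$ is relatively compact, and its limits solve
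$\partial_sH=\frac12\Delta H+H$. Every limit of $H_n^{\1_B}$ has the form
$\int e^{\zeta\,\ee\cdot y+\gamma(\zeta)s}\nu(d\zeta)$, where $\nu$ is a
probability measure on $[0,v]$.
\end{lemma}

\begin{proof}
By \eqref{eq:heat} and \eqref{eq:harnack}, $H_n^{\1_B}$ is locally bounded. Here
we use the upper bound in \eqref{eq:heat} for $s\ge0$ and the lower bound for
$s<0$. By \eqref{eq:dom}, $H_n^\phi$ is locally bounded too. It solves a linear
equation with bounded potential $F(U\phi)/U\phi$, which tends to $1$ locally
uniformly because $u_{t_n}(x_n)\to0$. Interior parabolic estimates give the first
assertion.

Since $u_t$ is radial and $|x_n+y|=|x_n|-\ee\cdot y+o(1)$, a limit of
$H_n^{\1_B}$ depends only on $s$ and $\ee\cdot y$. So Lemma \ref{lem:widder}
applies, and along the subsequence
\begin{equation}\label{eq:tilt}
 p_{t_n}(|x_n|+\eta)\longrightarrow
 \frac{\int\zeta e^{-\zeta\eta}\nu(d\zeta)}{\int e^{-\zeta\eta}\nu(d\zeta)}
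\end{equation}
locally uniformly in $\eta\in\R$. By Lemma \ref{lem:slope} the limit lies in
$[0,v]$. Letting $\eta\to\pm\infty$ shows that $\nu$ is carried by $[0,v]$.
\end{proof}

\begin{proposition}\label{prop:exponent}
For every admissible sequence with velocity $\xi$, we have $p_{t_n}(|x_n|)\to v$.
Moreover, for every $\phi\in\T$,
\begin{equation}\label{eq:homog}
 H_n^\phi(s,y)-Q_{t_n,x_n}(\phi)\,e^{\xi\cdot y+\gamma s}\longrightarrow0 .
\end{equation}
\end{proposition}

\begin{proof}
Say that an admissible sequence has exponent $\zeta$ if $H_n^{\1_B}$ converges and
$\nu=\delta_\zeta$. If $p_{t_n}(|x_n|)\to v$, then every limiting $\nu$ has mean
$v$ and is carried by $[0,v]$, so the exponent is $v$.

\emph{Step 1.} Suppose that $(t_n,x_n)$ and $(t_n,\tilde x_n)$ have exponents
$\zeta,\tilde\zeta>0$, and that $|x_n|\le|\tilde x_n|$. We claim that
\begin{equation}\label{eq:speeds}
 \gamma(\zeta)/\zeta\le\gamma(\tilde\zeta)/\tilde\zeta .
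\end{equation}
The ball $B_R$ contains every unit ball centred in $B_{R-1}$, and it is covered by
$KR^d$ unit balls centred in $B_R$. Hence the limit points of
$Q_{t_n,x_n}(\1_{B_R})$ lie in $[e^{\zeta(R-1)},KR^de^{\zeta R}]$, and likewise for
$\tilde x_n$. Take $R=as$ with $0<a<\gamma(\zeta)/\zeta$ and $s$ large. Then
$Q_{t_n,x_n}(u_s)\to e^{\gamma(\zeta)s}>KR^de^{\zeta R}$. By \eqref{eq:cross} with
$\chi=u_s$, we get $e^{\gamma(\tilde\zeta)s}\ge e^{\tilde\zeta(R-1)}$. Letting
$s\to\infty$ proves \eqref{eq:speeds}.

\emph{Step 2.} Let $v'>\sqrt2$ and $\delta>0$. By Lemma \ref{lem:speed}(b), the
average of $p_t$ over $[v't,(v'+\delta)t]$ tends to $v'+\delta/2$. The mean value
theorem and a diagonal argument give radii $\rho'_n$ with $\rho_n'/t_n\to v'$ and
$p_{t_n}(\rho'_n)\to v'$. The points $-\rho_n'\ee$ have exponent $v'$.

\emph{Step 3.} Suppose that $p_{t_n}(|x_n|)\to v_1<v$ along a subsequence, and fix
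$\zeta\in(v_1,v)$. Let $\hat\rho_n$ be the first radius beyond $|x_n|$ at which
$p_{t_n}=\zeta$. By Step 2, applied to every $v'>v$, it exists for large $n$ and
$\hat\rho_n/t_n\to v$. As $u_t$ is radially decreasing, $(t_n,-\hat\rho_n\ee)$ is
admissible. Pass to a subsequence along which it has a limiting measure $\nu$.

By \eqref{eq:tilt} and $v_1\ne\zeta$, we have $\liminf(\hat\rho_n-|x_n|)>0$. So the
right side of \eqref{eq:tilt} equals $\zeta$ at $\eta=0$ and is at most $\zeta$ for
small $\eta<0$. That function is strictly decreasing unless $\nu$ is a point mass.
Hence $\nu=\delta_\zeta$.

Steps 1 and 2 with $v'\downarrow v$ now give $\gamma(\zeta)/\zeta\le\gamma(v)/v$.
The reverse inequality holds as well. For $v>\sqrt2$ take $v'\uparrow v$, and for
$v=\sqrt2$ note that $\gamma(\zeta)/\zeta$ is minimal at $\sqrt2$. Thus
$1/\zeta+\zeta/2$ is constant on $(v_1,v)$, which is absurd.

This proves the first assertion, and \eqref{eq:homog} for $\phi=\1_B$. Let $H$ be a
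limit of $H_n^\phi$ for a general $\phi$. By \eqref{eq:dom},
$e^{-\xi\cdot y-\gamma s}H$ is bounded on $\R\times\R^d$. It solves a heat equation
with constant drift, so it is constant by Liouville's theorem.
\end{proof}

\begin{lemma}\label{lem:tail}
Let $(t_n,x_n)$ be admissible, $\psi\in\T$ and $s\ge0$. There is $K$ such that, for
all large $n$ and all $r\ge0$,
\[
 U_{t_n-s}\bigl(\psi\1_{\{|x|\ge r\}}\bigr)(x_n)\le Ke^{-r}u_{t_n}(x_n).
\]
\end{lemma}

\begin{proof}
If $|x|\ge|y|$, then $|x+y|\le2|x|$. So there are $A,k$, independent of $r$, with
$\psi\1_{\{|x|\ge r\}}\le A\tau_yu_k$ whenever $|y|=r$. Take $y=rx_n/|x_n|$ and put
$t=t_n-s+k$. The left side is then at most $Au_t(|x_n|+r)$. By Lemma
\ref{lem:compact}, $u_t(x_n)\le Ku_{t_n}(x_n)$, so it suffices to show that
$u_t(|x_n|+r)\le e^{-r}u_t(|x_n|)$.

For any fixed $M$, Proposition \ref{prop:exponent} gives $p_t\ge1$ on $[|x_n|,Mt]$
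for large $n$. This settles the case $|x_n|+r\le Mt$. If $M$ is large, the other
case follows from \eqref{eq:gauss} and the bound $u_t(x_n)\ge e^{-Kt}$ given by
\eqref{eq:heat}.
\end{proof}

\subsection{The limiting functionals.}

\begin{lemma}\label{lem:cont}
\textup{(a)} Let $C:\T\to[0,\infty)$ be monotone and satisfy \eqref{eq:cov}. If
$\phi_j\le\phi\in\T$ and $\phi_j\to0$ almost everywhere, then $C(\phi_j)\to0$.

\textup{(b)} Every admissible sequence with velocity $\xi$ has a subsequence along
which $Q_{t_n,x_n}$ converges pointwise on $\T$ to an element of $\Hc_\xi$.
\end{lemma}

\begin{proof}
(a) The functions $U_1\phi_j\le eP_1\phi_j$ tend to $0$ uniformly and have a common
Gaussian bound. So there is $k$ such that, for each $y$, we have
$U_1\phi_j\le\tau_yu_k$ for large $j$. Hence
$\limsup C(\phi_j)\le Ke^{\xi\cdot y}$, and $y$ is arbitrary.

(b) By \eqref{eq:homog}, part (a) applies to $\limsup_nQ_{t_n,x_n}$. Extract a
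subsequence along which $Q_{t_n,x_n}$ converges on all rational-valued dyadic step
functions. Each $\phi\in\T$ is an almost everywhere limit of such functions,
dominated in $\T$. Since $|Q(\phi)-Q(\psi)|\le Q(|\phi-\psi|)$, the convergence
extends to $\T$. The limit satisfies \eqref{eq:cov} by \eqref{eq:homog}, and it
inherits the other properties from $U_t$.
\end{proof}

\subsection{Localization.}
For $C\in\Hc_\xi$ write $J(R)=C(\1_{B_R})$. This function is continuous by Lemma
\ref{lem:cont}(a). Inscribing one ball in another, and covering $B_R$ by unit balls
centred on a lattice, we obtain
\begin{equation}\label{eq:J}
 J(R+r)\ge e^{vr}J(R),\qquad
 e^{v(R-1)}\le J(R)\le KR^{(d-1)/2}e^{vR}\qquad(R\ge1,\ r\ge0).
\end{equation}
For the upper bound we used $\int_{B_R}e^{-\xi\cdot x}dx\le KR^{(d-1)/2}e^{vR}$.
Given $R$ and $\delta$, define the shell
\[
 I_s=\bigl\{x:\ \bigl||x|-R-vs\bigr|\le\delta s\bigr\}.
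\]

\begin{lemma}\label{lem:window}
For $\delta>0$ there are $K_\delta,c_\delta>0$ such that, for all $C\in\Hc_\xi$ and
$R,s\ge1$,
\begin{align}
 \sum_{k\ge0}C\bigl(u^R_s\1_{\{x\notin I_s,\ |x|\ge k\}}\bigr)
 &\le K_\delta R^{d+1}e^{vR+\gamma s-c_\delta s},\label{eq:shell}\\
 C\bigl(u_s\1_{\{|x+\xi s|>\delta s\}}\bigr)&\le K_\delta e^{\gamma s-c_\delta s}.
 \label{eq:cone}
\end{align}
\end{lemma}

\begin{proof}
Let $v'>v$. By Lemma \ref{lem:speed}(b), on the unit ball centred at $-v't\ee$ we
have $u_t\ge\varepsilon_t$, where $\varepsilon_t=e^{-t(v'^2/2-1)+o(t)}$. By
\eqref{eq:cov}, $C(\varepsilon_t\1_B)\le e^{-t(vv'-\gamma)}$. The ratio
$(vv'-\gamma)/(v'^2/2-1)$ tends to $1$ as $v'\downarrow v$, also when $v=\sqrt2$.
Therefore $C(\varepsilon\1_B)\le K_\vartheta\varepsilon^\vartheta$ for every
$\vartheta\in(0,1)$. Subadditivity and Lemma \ref{lem:cont}(a) then give
\begin{equation}\label{eq:cover}
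 C(\phi)\le K_\vartheta\sum_{z\in d^{-1/2}\mathbb Z^d}\
 \sup_{x\in z+B}e^{-\xi\cdot x}\phi(x)^\vartheta .
\end{equation}
Write $|x|=R+as$. By \eqref{eq:heat},
$u^R_s(x)\le K_\vartheta e^{-s(\vartheta a_+^2/2-1)_+}$. Hence
\[
 e^{v|x|}u_s^R(x)^\vartheta\le K_\vartheta e^{vR+s\Phi_\vartheta(a)},\qquad
 \Phi_\vartheta(a)=va-\vartheta(\vartheta a_+^2/2-1)_+ .
\]
Since $v\ge\sqrt2$, the function $\Phi_1$ has maximum $\gamma$, attained only at
$a=v$. So for $\vartheta$ close to $1$ we have
$\Phi_\vartheta(a)\le\gamma-c_\delta(1+a_+)$ whenever $|a-v|>\delta$. Now
\eqref{eq:shell} follows from \eqref{eq:cover} and
$\sum_z(1+|z|)e^{-c_\delta(|z|-R)_+}\le K_\delta R^{d+1}$.

For \eqref{eq:cone}, take $R=1$ and $s$ large. By \eqref{eq:shell} it suffices to
consider the points with $|a-v|\le\delta/4$. Those with $|x+\xi s|>\delta s$
satisfy $-\xi\cdot x\le v|x|-c_\delta s$. Apply \eqref{eq:cover} again, noting that
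$\max\Phi_\vartheta\to\gamma$ as $\vartheta\to1$.
\end{proof}

\begin{lemma}\label{lem:G}
There is a function $\delta_t\to0$ such that the sets
\[
 G_t=\{x:\ |x+\xi t|\le\delta_tt,\ u_t(x)\le\delta_t\}
\]
have the following properties for every $C\in\Hc_\xi$.

\textup{(a)} For every integer $k\ge0$, $C(u_{t+k}\1_{G_t^c})=o(e^{\gamma t})$.

\textup{(b)} Let $R\ge1$ and $0\le\phi_t\le Au_{t+k}$. If $\phi_t/u_t^R\to a$
uniformly on $G_t$ along a sequence of times, then
$e^{-\gamma t}C(\phi_t)\to aJ(R)$ along that sequence.
\end{lemma}

\begin{proof}
(a) Fix $\delta>0$. By \eqref{eq:gauss}, the set $\{u_t>\delta\}$ lies in the ball
of radius $\sqrt2\,t-\frac d{2\sqrt2}\log t+K_\delta$. Since $v\ge\sqrt2$ and
$\sqrt2\,v\le\gamma$, \eqref{eq:J} gives
$C(\1_{\{u_t>\delta\}})\le K_\delta t^{-1/2}e^{\gamma t}$. Combine this with
\eqref{eq:cone}, and let $\delta$ tend to $0$ slowly enough. All bounds are uniform
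in $C$.

(b) Points of $G_t$ form admissible sequences. So by \eqref{eq:homog},
$\tau_yu^R_t/u_t^R\to e^{\xi\cdot y}$ uniformly on $G_t$. If $e^{\xi\cdot y}>a$, then
$\phi_t\le\tau_yu_t^R$ on $G_t$ for large $t$. By (a) and subadditivity,
$\limsup e^{-\gamma t}C(\phi_t)\le e^{\xi\cdot y}J(R)$. The lower bound follows in
the same way from $e^{\xi\cdot y}<a$.
\end{proof}

\section{Proof of Theorem \ref{thm:ratio}}\label{sec:ratio}

Fix $\xi$ with $v\ge\sqrt2$. Take $t_n\to\infty$ and any points $x_n\in G_{t_n}$.
Put $\tilde x_n=-(v+\delta_{t_n})t_n\ee$, so that
$G_{t_n}\subset B_{|\tilde x_n|}$. Both sequences are admissible with velocity
$\xi$. By Lemma \ref{lem:cont}(b) we may assume that
\[
 Q_{t_n,x_n}\to C\in\Hc_\xi,\qquad Q_{t_n,\tilde x_n}\to\tilde C\in\Hc_\xi .
\]
We shall prove that $C=\tilde C$. A tilde always marks the quantity attached to
$\tilde x_n$.

\subsection{An ordering of the two limits.}
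Put $h(R)=\log(\tilde J(R)/J(R))$ for $R\ge1$. The functions $J,\tilde J$ are
continuous and increase strictly to infinity. So \eqref{eq:cross} shows that, for
radial $\chi\in\T$,
\begin{equation}\label{eq:order}
 C(\chi)=J(R)\quad\Longrightarrow\quad\tilde C(\chi)\ge\tilde J(R).
\end{equation}
Given $R'>R$, choose $s$ with $e^{\gamma s}J(R)=J(R')$ and apply \eqref{eq:order} to
$\chi=u_s^R$. This gives $h(R)\ge h(R')$, so $h$ is nonincreasing. Applying
\eqref{eq:order} to $U_s\chi$ with $s$ large gives
\begin{equation}\label{eq:Dpos}
 \tilde C(\chi)\ge e^{h(\infty)}C(\chi)\qquad\text{for all radial }\chi\in\T .
\end{equation}
Finally, \eqref{eq:J} yields
\begin{equation}\label{eq:hlog}
 0\ge h(R)\ge-K-\tfrac{d-1}2\log R .
\end{equation}

\subsection{Boundedness of $h$.}

\begin{proposition}\label{prop:h}
We have $h(\infty)>-\infty$.
\end{proposition}

\begin{proof}
For $d=1$ this is \eqref{eq:hlog}, so let $d\ge2$. Fix $\delta\in(0,1)$ and $R\ge4$.
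In this proof, constants without a subscript do not depend on $\delta,R,s$ or $n$.

\emph{Step 1: the curvature identity.} Let $\Pc_s=U'_{t_n-s}(u^R_s)$. Define numbers
$A_n(s)$ and probability measures $\mu_{n,s}$ on $\R^d$ by
\[
 A_n(s)=\frac{\Pc_sw^R_s(x_n)}{u^R_{t_n}(x_n)},\qquad
 \mu_{n,s}(g)=\frac{\Pc_s(gw_s^R)(x_n)}{\Pc_sw_s^R(x_n)}.
\]
By \eqref{eq:w}, $\frac d{ds}\Pc_sw^R_s=-\frac{d-1}2\Pc_s(|x|^{-2}w^R_s)$. As
$s\to0$, both $w^R_s$ and $\partial_Ru^R_s$ tend to the surface measure on
$\partial B_R$. Therefore $A_n(0+)=A_n:=\partial_R\log u^R_{t_n}(x_n)$, and
\begin{equation}\label{eq:curv}
 \log A_n=\log A_n(S)+\frac{d-1}2\int_0^S\mu_{n,s}(|x|^{-2})\,ds .
\end{equation}
Moreover $A_n(s)\ge A_n(t_n)$, and $A_n(t_n)\to v$ by \eqref{eq:homog}. In
particular, $A_n(s)\ge1$ for all $s$ when $n$ is large. All statements in Steps 1
and 2 hold with tildes as well.

\emph{Step 2: tail estimates.} For $s\ge1$, Lemma \ref{lem:slope} gives
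$w^R_s\le K\sum_{k\ge0}u^R_s\1_{\{|x|\ge k\}}$. Apply \eqref{eq:lin} to each term.
By Lemma \ref{lem:tail} we may let $n\to\infty$ inside the sum. Then
\eqref{eq:homog}, \eqref{eq:J} and \eqref{eq:shell} give
\begin{equation}\label{eq:mutail}
 \limsup_nA_n(s)\,\mu_{n,s}(I_s^c)\le\varepsilon_s:=K_\delta R^{d+1}e^{-c_\delta s}.
\end{equation}
On $I_S$ we have $w^R_S\le(v+\delta+o(1))u^R_S$ as $S\to\infty$, by Lemma
\ref{lem:slope}. Also $\Pc_Su^R_S\le u^R_{t_n}$ by \eqref{eq:lin}. Since
\eqref{eq:mutail} holds for every $\delta$, we conclude that
\begin{equation}\label{eq:AS}
 \limsup_{S\to\infty}\limsup_nA_n(S)\le v\le\liminf_n\inf_SA_n(S).
\end{equation}

Next we treat the singularity of $|x|^{-2}$. On $B_{R/2}$, interior estimates give
$w_s^R\le K\min(1,|x|^{1/2})$ for all $s>0$. There we also have
$u^R_s\ge u_s(0)\ge c$, by Lemma \ref{lem:speed}(a). As $|x|^{-3/2}$ is locally
integrable, \eqref{eq:heat} gives
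\[
 P_1\bigl(|x|^{-2}w^R_s\1_{B_{R/2}}\bigr)\le KP_1\1_{B_{R/2}}
 \le KU_1(c\1_{B_{R/2}}),\qquad U_1(c\1_{B_{R/2}})\le u^R_{s+1}.
\]
We have $\Pc_s\le e\,\Pc_{s+1}P_1$ on nonnegative functions. So \eqref{eq:lin} bounds
$\mu_{n,s}(|x|^{-2}\1_{B_{R/2}})$ by $Ku^{R/2}_{t_n-s}(x_n)/u^R_{t_n}(x_n)$. By
\eqref{eq:homog} and \eqref{eq:J}, for every $S$,
\begin{equation}\label{eq:sing}
 \limsup_n\int_0^S\mu_{n,s}\bigl(|x|^{-2}\1_{B_{R/2}}\bigr)ds
 \le K\frac{J(R/2)}{J(R)}\le Ke^{-vR/2}.
\end{equation}

Lastly, let $j$ be an integer and $R\in[j,j+1]$. Comparison with the heat equation
gives $\partial_Ru^R_1\le K_j(1+|x|)u^R_1$. Since
$\partial_Ru^R_{t_n}=\Pc_1\partial_Ru_1^R$, \eqref{eq:lin} and Lemma \ref{lem:tail}
with $\psi=u_1^{j+1}$ show that
\begin{equation}\label{eq:Abdd}
 A_n\le K_j\qquad\text{for all }R\in[j,j+1]\text{ and all large }n.
\end{equation}

\emph{Step 3: comparison of $\mu$ and $\tilde\mu$.} We claim that for $s\ge1$,
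\begin{equation}\label{eq:key}
 \limsup_n\sup_r\,(\mu_{n,s}-\tilde\mu_{n,s})(I_s\cap B_r)
 \le K\bigl[h(R-1)-h(R+\gamma s)\bigr]+\varepsilon_s .
\end{equation}
Inscribing $B_{R-1}$ in $B_R$ gives $u^{R-1}_s(\rho)\le u^R_s(\rho+1)$. The ball
$B_R$ is covered by $K$ translates of $B_{R-1}$ by vectors of length at most $2$, so
$u^R_s(\rho+2)\le Ku^{R-1}_s(\rho)$. On $I_s$, \eqref{eq:wshift} gives
$w^R_s(\rho+\eta)\ge cw^R_s(\rho)$ for $0\le\eta\le3$. Hence there is a constant
$c_0>0$, independent of $\delta,R,s$, such that $\psi=c_0w^R_s\1_{I_s}$ satisfies
\[
 \psi\le u^R_s-u_s^{R-1},\qquad 2\psi\le u_s^{R-1}.
\]
Fix $r$, and put $\psi_1=\psi\1_{B_r}$ and $\psi_2=\psi-\psi_1$. For
$(\alpha,\beta)\in[0,1]^2$ define
\[
 \chi=u^{R-1}_s+\alpha\psi_1-\beta\psi_2,\qquad
 T=U_{t_n-s}\chi(x_n),\qquad \ell_i=U'_{t_n-s}(\chi)\psi_i(x_n).
\]
Then $\psi_i\le\chi\le u^R_s$. Write $T_0=u^{R-1}_{t_n}(x_n)$ for the value of $T$ at
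$(0,0)$. By \eqref{eq:lin}, $0\le\ell_i\le T_0$.

The functions $\ell_i$ are continuous. So the system
$(\dot\alpha,\dot\beta)=(\ell_2,\ell_1)$, started at $(0,0)$, has a solution in
$[0,1]^2$ up to time $1/T_0$. Along it $T$ is constant, while $\tilde T$ decreases at
rate $\ell_1\tilde\ell_2-\ell_2\tilde\ell_1$. Since $\chi\le u^R_s$ and $F'$ is
nonincreasing, Lemma \ref{lem:KM} shows that this rate is at least
\[
 \mathcal D=\Pc_s\psi_1(x_n)\,\Pc_s\psi_2(\tilde x_n)
 -\Pc_s\psi_2(x_n)\,\Pc_s\psi_1(\tilde x_n)\ge0 .
\]
At the final time, therefore, $T=T_0$ and $\tilde T\le\tilde T_0-\mathcal D/T_0$.

Define $R_*$ by $J(R_*)=e^{\gamma s}J(R-1)$. By \eqref{eq:J}, $R_*\le R+\gamma s$. If
$R'<R_*$, then $T_0>u^{R'}_{t_n-s}(x_n)$ for large $n$. Applying \eqref{eq:cross} to
the final $\chi$ gives $\tilde T_0-\mathcal D/T_0\ge u^{R'}_{t_n-s}(\tilde x_n)$, for
every $r$. Let $n\to\infty$ and then $R'\uparrow R_*$. We get
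\begin{align*}
 \limsup_n\sup_r\frac{\mathcal D}{T_0\tilde T_0}
 &\le1-\frac{\tilde J(R_*)}{e^{\gamma s}\tilde J(R-1)}\\
 &=1-e^{h(R_*)-h(R-1)}\le h(R-1)-h(R+\gamma s).
\end{align*}
On the other hand, $A_n(s)\ge1$ and $u^R_{t_n}(x_n)\ge T_0$, and likewise with tildes.
Omitting the indices $n,s$, we find
\begin{align*}
 \frac{\mathcal D}{c_0^2\,T_0\tilde T_0}
 &\ge\mu(I\cap B_r)\,\tilde\mu(I)-\tilde\mu(I\cap B_r)\,\mu(I)\\
 &\ge(\mu-\tilde\mu)(I\cap B_r)-\tilde\mu(I^c).
\end{align*}
With \eqref{eq:mutail}, this proves \eqref{eq:key}.

\emph{Step 4: a recursion for the increments of $h$.} Let
$g=\min(|x|^{-2},4R^{-2})$. On $I_s$ this function is radially decreasing and at most
$K(R+s)^{-2}$, and its oscillation is at most $K\delta(R+s)^{-2}$. Integrating by
parts in the radius and using \eqref{eq:mutail} and \eqref{eq:key}, we get for
$s\ge1$
\[
 \limsup_n(\mu_{n,s}-\tilde\mu_{n,s})(g)
 \le K\delta\,\frac{h(R-1)-h(R+\gamma s)}{(R+s)^2}+K\varepsilon_s .
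\]
We use this for $s\ge\sqrt R$, and the bound $g\le4R^{-2}$ for $s<\sqrt R$. Subtract
from \eqref{eq:curv} its version with tildes, and treat $B_{R/2}$ by \eqref{eq:sing}.
Let $n\to\infty$ using Fatou's lemma, and then $S\to\infty$ using \eqref{eq:AS}. This
gives
\[
 \limsup_n\log\frac{A_n}{\tilde A_n}
 \le K\delta\int_0^\infty\frac{h(R-1)-h(R+\gamma s)}{(R+s)^2}\,ds+K_\delta R^{-3/2}.
\]
The same estimates, applied to \eqref{eq:curv} alone, give $\limsup_nA_n\le K$ for
$R\ge R_\delta$.

Put $q_j=h(j)-h(j+1)\ge0$. By the definition of $A_n$, we have
$q_j=\lim_n\int_j^{j+1}(A_n-\tilde A_n)\,dR$. Also
$A_n-\tilde A_n\le A_n\log(A_n/\tilde A_n)$, and \eqref{eq:Abdd} allows us to use
Fatou's lemma again. For $R\in[j,j+1]$, the difference $h(R-1)-h(R+\gamma s)$ is at
most the sum of the $q_i$ with $j-1\le i\le j+1+\gamma s$. Integrating in $s$, we
obtain
\begin{equation}\label{eq:rec}
 q_j\le K\delta\sum_{i\ge j-1}\frac{q_i}{i}+K_\delta\,j^{-3/2},\qquad j\ge j_\delta .
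\end{equation}

Fix $\delta$ with $3K\delta\le1/2$, where $K$ is the constant in \eqref{eq:rec}. Let
$a_j=\min(1,\sqrt{N/j})$ and $\Sigma_N=\sum_{j\ge j_\delta}a_jq_j$. This sum is finite
by \eqref{eq:hlog}. Since $\sum_{j\le i+1}a_j\le3ia_i$, multiplying \eqref{eq:rec} by
$a_j$ and summing gives
$\Sigma_N\le\frac12(\Sigma_N+q_{j_\delta-1})+K_\delta$. So $\Sigma_N$ is bounded in
$N$, and $\sum_jq_j<\infty$.
\end{proof}

\subsection{Equality of the two limits.}

\begin{lemma}\label{lem:radial}
We have $C(\chi)=\tilde C(\chi)$ for every radial $\chi\in\T$.
\end{lemma}

\begin{proof}
Put $D=\tilde C-e^{h(\infty)}C$. By \eqref{eq:Dpos}, $D\ge0$ on radial functions. By
Proposition \ref{prop:h},
\begin{equation}\label{eq:Dsmall}
 D(\1_{B_R})/\tilde J(R)=1-e^{h(\infty)-h(R)}\longrightarrow0\qquad(R\to\infty).
\end{equation}
We show that $D(\chi)=0$. This is clear if $\tilde C(\chi)=0$. Otherwise take $s$
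large, put $\chi_s=U_s\chi$, and define $R$ by $\tilde J(R)=2\tilde C(\chi_s)$. For
large $n$ we have $U_{t_n}\chi_s(\tilde x_n)<u^R_{t_n}(\tilde x_n)$. By
\eqref{eq:cross}, the radial functions
\[
 \phi_n=U_{t_n}\chi_s\cdot\1_{B_{|\tilde x_n|}},\qquad\psi_n=u^R_{t_n}-\phi_n
\]
are therefore nonnegative. Subadditivity gives
\[
 e^{-\gamma t_n}C(\psi_n)\ge J(R)-C(\chi_s).
\]
Since $G_{t_n}\subset B_{|\tilde x_n|}$, Lemma \ref{lem:G}(a) gives
$e^{-\gamma t_n}\tilde C(\phi_n)\to\tilde C(\chi_s)$. By concavity and Lemma
\ref{lem:G}(b),
\[
 \tilde C(\phi_n)+\tilde C(\psi_n)\le2\tilde C(u^R_{t_n}/2)
 =(\tilde J(R)+o(1))\,e^{\gamma t_n}.
\]
Combining these three facts,
$0\le e^{-\gamma t_n}D(\psi_n)\le D(\1_{B_R})-D(\chi_s)+o(1)$. Hence
\[
 \frac{D(\chi)}{\tilde C(\chi)}=\frac{D(\chi_s)}{\tilde C(\chi_s)}
 \le\frac{2D(\1_{B_R})}{\tilde J(R)}.
\]
Let $s\to\infty$ and use \eqref{eq:Dsmall} to get $D(\chi)=0$. Taking $\chi=\1_B$
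shows that $h(\infty)=0$.
\end{proof}

\begin{lemma}\label{lem:angle}
An element $C$ of $\Hc_\xi$ is determined by its values on radial functions.
\end{lemma}

\begin{proof}
Replacing $\phi$ by $U_1\phi$, it suffices to determine $C(\phi)$ for continuous
$\phi$. Consider the radial function $\chi_t(x)=U_t\phi(-|x|\ee)$. Let
$\omega_\delta=\sup|\phi\circ O-\phi|$, the supremum being over orthogonal maps $O$
with $\|O-\mathrm{Id}\|\le\delta$. For large $t$ and $x\in G_t$, we have $-|x|\ee=Ox$
for such an $O$. Hence $|\chi_t-U_t\phi|\le U_t\omega_\delta$ on $G_t$. Outside $G_t$,
both functions are at most $Au_{t+k}$, by \eqref{eq:dom}. Lemma \ref{lem:G}(a) gives
\[
 \limsup_t|e^{-\gamma t}C(\chi_t)-C(\phi)|\le C(\omega_\delta).
\]
The right side tends to $0$ with $\delta$, by Lemma \ref{lem:cont}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ratio}]
Fix $t_n\to\infty$ such that $Q_{t_n,\tilde x_n}$ converges to some
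$\tilde C\in\Hc_\xi$. By Lemmas \ref{lem:radial} and \ref{lem:angle}, every
subsequential limit of $Q_{t_n,x_n}$ with $x_n\in G_{t_n}$ equals $\tilde C$. Thus
$U_{t_n}\phi/u_{t_n}\to\tilde C(\phi)$ uniformly on $G_{t_n}$. Lemma \ref{lem:G}(b),
with $\phi_t=U_t\phi$ and $R=1$, shows that every element of $\Hc_\xi$ equals
$\tilde C$. Convergence along every admissible sequence now follows from Lemma
\ref{lem:cont}(b).

If $\xi_j\to\xi$, choose $t_j\ge j$ with
$|Q_{t_j,-\xi_jt_j}(\phi)-C_{\xi_j}(\phi)|\le1/j$. The sequence $(t_j,-\xi_jt_j)$ is
admissible with velocity $\xi$, so $C_{\xi_j}(\phi)\to C_\xi(\phi)$.
\end{proof}

Extend $\xi\mapsto C_\xi(\phi)$ continuously to $\R^d$. By a subsequence argument,
Theorem \ref{thm:ratio} gives, for every $M$,
\begin{equation}\label{eq:unif}
 \sup\bigl\{|Q_{t,x}(\phi)-C_{-x/t}(\phi)|:\ |x|\le Mt,\ u_t(x)\le\varepsilon\bigr\}
 \longrightarrow0\qquad(t\to\infty,\ \varepsilon\to0).
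\end{equation}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

For $0\le\phi\le1$, the branching property gives
\begin{equation}\label{eq:branch}
 \E\Bigl[\prod_{x\in\theta^\lambda_t}(1-\phi(x))\Bigm|\theta\Bigr]
 =\prod_{x\in\theta}\bigl(1-U_t\phi(x-\lambda t)\bigr).
\end{equation}

\subsection{Construction and invariance of $\Ec^\Lambda$.}
Given $\Lambda$, take a Poisson process whose intensity is the image of
$\Lambda(d\xi)/u_t(-\xi t)$ under $\xi\mapsto-\xi t$. Run BBM without drift from it for
time $t$. With $\phi=1-e^{-f}$, the result has Laplace functional
$\E\exp(-\int Q_{t,-\xi t}(\phi)\Lambda(d\xi))$. By \eqref{eq:unif}, this converges to
the right side of \eqref{eq:laplace}. By Lemma \ref{lem:cont}(a), the limit tends to $1$
when $f$ is replaced by $\varepsilon f$ and $\varepsilon\to0$. These processes are
therefore tight, and their limit in law is the required $\Ec^\Lambda$.

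By monotone approximation and Lemma \ref{lem:cont}(a),
\begin{equation}\label{eq:ext}
 \E\prod_{x\in\Ec^\Lambda}(1-\phi(x))=\E\exp\Bigl(-\int C_\xi(\phi)\Lambda(d\xi)\Bigr)
\end{equation}
for all continuous $\phi\in\T$ with $\phi\le1$. For $\xi\in\Gamma_\lambda$,
\eqref{eq:cov} gives $C_\xi(\tau_{-\lambda t}U_t\phi)=C_\xi(\phi)$. By
\eqref{eq:branch} and \eqref{eq:ext}, $\Ec^\Lambda$ is a fixed point.

\subsection{A priori properties of a fixed point.}

\begin{proposition}\label{prop:apriori}
Let $\Pi$ be a fixed point, and let $n\to\infty$ through the integers.
\begin{enumerate}
\item The variables $Z_n=\sum_{x\in\Pi}u_n(x-\lambda n)$ are tight.
\item $\sup_{x\in\Pi}u_n(x-\lambda n)\to0$ in probability.
\item There is $M$ such that, for all compactly supported $\phi\in\T$, the sum of
$U_n\phi(x-\lambda n)$ over the points $x\in\Pi$ with $|x|>Mn$ tends to $0$ in
probability.
\end{enumerate}
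\end{proposition}

\begin{proof}
Extend the evolution to a stationary Markov chain $(\Pi_k)_{k\le0}$, and let
$\mathcal F_{-n}=\sigma(\Pi_k,\,k\le-n)$. Take $\phi=\frac12\1_B$, so that
$u_n\le2U_n\phi$. By \eqref{eq:branch},
\[
 N_n=\prod_{x\in\Pi_{-n}}\bigl(1-U_n\phi(x-\lambda n)\bigr)
 =\E\bigl[2^{-\Pi_0(B)}\bigm|\mathcal F_{-n}\bigr].
\]
This reverse martingale converges almost surely and in $L^2$. Its limit is positive,
because $\Pi_0(B)<\infty$. As $\sum_xU_n\phi(x-\lambda n)\le-\log N_n$, we get (1).

For (2), condition on $\mathcal F_{-n}$. Then $N_{n-1}$ is distributed as a product of
independent variables $Y_x$, $x\in\Pi_{-n}$. Here $Y_x$ collects the factors of the
descendants of $x$ after one unit of time, and it has mean
$m_x=1-U_n\phi(x-\lambda n)$. With $\sigma_x^2=\operatorname{Var}(Y_x)/m_x^2$, we have
\[
 \prod_x(1+\sigma_x^2)=\E[N_{n-1}^2\mid\mathcal F_{-n}]/N_n^2\longrightarrow1
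 \quad\text{in probability}.
\]
So it suffices to show that $m_x\ge1-K\sigma_x$.

Let $Y'$ be the factor of a single particle which moves from $x$ for one unit of time.
With probability $e^{-b}$ there is no branching, and then $Y_x$ is distributed as $Y'$.
Hence $\|Y'\|_2\le m_x(1+K\sigma_x)$. Now let $\mathcal A$ be the event that there is
exactly one branching, with at least two children. Its probability is a positive
constant, so $\E[Y_x\mid\mathcal A]\ge m_x(1-K\sigma_x)$. Given $\mathcal A$, the factor
of each child is distributed as $Y'$. By the Cauchy--Schwarz inequality,
$\E[Y_x\mid\mathcal A]\le\|Y'\|_2^2$. Together these give
$m_x\ge(1-K\sigma_x)(1+K\sigma_x)^{-2}$, as required.

For (3) we compare two different times, as is done in \cite{CGS1,CCSZ}. By
\eqref{eq:heat}, if $M$ is large in terms of $\lambda$ and $b$, then
$U_n\phi(x-\lambda n)\le e^{-n}u_{2n}(x-2\lambda n)$ for $|x|>Mn$ and large $n$. The sum
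in (3) is thus at most $e^{-n}Z_{2n}$.
\end{proof}

\subsection{Identification of a fixed point.}
Let $\Pi$ be a fixed point and put
\[
 \Lambda_n=\sum_{x\in\Pi,\ |x|\le Mn}u_n(x-\lambda n)\,\delta_{\lambda-x/n}.
\]
These measures live on a fixed compact set and have tight total masses. So they converge
in law along a subsequence to a random finite measure $\Lambda$. By Proposition
\ref{prop:apriori}(2) and Lemma \ref{lem:speed}(a), $\Lambda$ is carried by
$\{|\xi|\ge\sqrt2\}$.

Let $\phi=1-e^{-f}$ with $f\in C_c^+(\R^d)$. By Proposition \ref{prop:apriori} and
\eqref{eq:unif},
\[
 -\sum_{x\in\Pi}\log\bigl(1-U_n\phi(x-\lambda n)\bigr)-\int C_\xi(\phi)\,\Lambda_n(d\xi)
 \longrightarrow0\quad\text{in probability}.
\]
Since $\Pi$ is fixed, \eqref{eq:branch} shows that its Laplace functional is the right
side of \eqref{eq:laplace}.

It remains to show that $\Lambda$ is carried by $\Gamma_\lambda$. Fix $k\in\mathbb Z$. By
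\eqref{eq:homog} and Proposition \ref{prop:apriori},
\[
 Z_{n+k}\ge\int e^{k(\gamma(\xi)-\lambda\cdot\xi)}\Lambda_n(d\xi)-o(1),
\]
where $o(1)$ tends to $0$ in probability. Hence the variables
$\int e^{k(\gamma(\xi)-\lambda\cdot\xi)}\Lambda(d\xi)$, $k\in\mathbb Z$, form a tight
family. Letting $k\to\pm\infty$ shows that, almost surely, $\gamma(\xi)=\lambda\cdot\xi$
for $\Lambda$-almost every $\xi$.

\subsection{Uniqueness of the law of $\Lambda$.}
Take finitely many $\alpha_i>0$ and $y_i\in\R^d$, and put
$\phi_t=\sum_i\alpha_i\tau_{y_i}u_t$. Let $\xi\in\Gamma_\lambda$. By \eqref{eq:homog} and
Lemma \ref{lem:G}(b),
\[
 C_\xi(\tau_{-\lambda t}\phi_t)=e^{-\gamma(\xi)t}C_\xi(\phi_t)
 \longrightarrow\sum_i\alpha_ie^{\xi\cdot y_i}.
\]
The left side is at most $\sum_i(1+\alpha_i)e^{\xi\cdot y_i}$, by subadditivity and
concavity. Apply \eqref{eq:ext} to $\tau_{-\lambda t}\phi_t\wedge1$ and let $t\to\infty$.
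It follows that the law of $\Ec^\Lambda$ determines the joint law of the integrals
$\int e^{\xi\cdot y}\Lambda(d\xi)$, $y\in\R^d$. The exponentials span a dense subspace of
the continuous functions on the compact set $\Gamma_\lambda$, so the law of $\Lambda$ is
determined. This completes the proof of Theorem \ref{thm:main}.\qed

\begin{proof}[Proof of Corollary \ref{cor:cases}]
The set $\Gamma_\lambda$ is empty in case (1), the single point $\xi$ in case (2), and a
cap of dimension $d-1$ in case (3). By \eqref{eq:cov}, translating $\Ec^\Lambda$ by $y$
replaces $\Lambda(d\xi)$ by $e^{\xi\cdot y}\Lambda(d\xi)$. In case (2), write
$\Lambda=e^{|\xi|S}\delta_\xi$. In case (3), note that translations preserve the support
of $\Lambda$, and use the uniqueness of its law.
\end{proof}

\section{An additional remark: infinite mean}\label{sec:remarks}

Suppose now that $L$ is finite almost surely and $\E L=\infty$. Let $b>0$ be arbitrary.
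The population may explode, and we count the particles that have finitely many ancestors.
Then $U_t$ is the increasing limit of the semigroups $U_t^{(k)}$ with offspring
$L\wedge k$. In particular, $U_t$ is concave and $u_t$ is radially nonincreasing.

\begin{proposition}\label{prop:infinite}
If $\E L=\infty$, then for every $d$ and $\lambda$ the only fixed point is the empty
process.
\end{proposition}

\begin{proof}
Let $\Pi$ be a fixed point. Parts (1) and (2) of Proposition \ref{prop:apriori} still
hold, since their proofs use no moment of $L$. Put $\beta_k=b(\E[L\wedge k]-1)$, which
tends to infinity.

Fix a large $k$. Suppose that $\varepsilon=u_n(z)$ is small enough in terms of $k$. Then
$|z|\ge1$, by Lemma \ref{lem:speed}(a) for the truncated process. Also
$u_n\ge\varepsilon\1_{B_{|z|}}$. The Feynman--Kac formula gives
\[
 u_{n+1}(z-\lambda)\ge U_1^{(k)}(\varepsilon\1_{B_{|z|}})(z-\lambda)
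 \ge\tfrac12e^{\beta_k}\varepsilon\,P_1\1_{B_{|z|}}(z-\lambda)\ge ce^{\beta_k}u_n(z),
\]
where $c$ depends only on $d$ and $\lambda$. So $Z_{n+1}\ge ce^{\beta_k}Z_n$ with
probability tending to $1$. As $k$ is arbitrary and $(Z_n)$ is tight, $Z_n\to0$ in
probability. By \eqref{eq:branch}, $\mathbb P(\Pi(B)>0)\le\E[Z_n\wedge1]\to0$. Every
translate of $\Pi$ is again a fixed point, so $\Pi$ is empty.
\end{proof}

\end{document}
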